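\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\LL}{\mathcal{L}}

\begin{document}

\title{A capacity criterion for the observability of parabolic equations
from an arbitrary set in time, and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all the sets of times, and all the measures in time, from which
a parabolic equation with space-time dependent lower order terms can be
observed on a given open subset of the domain. A set $E$ has this property if
and only if it contains a decreasing sequence $(t_m)$ with
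$\sum_m 2^{-m}\log\frac{1}{t_m-t_{m+1}}<\infty$. This series defines a
capacity, and the logarithm of the best observability constant is of the order
of the inverse of the capacity of $E$. When the criterion fails, no nonzero
state of the dual system can be driven to zero. As applications, we obtain a
bang-bang theorem for an arbitrary measure in time and the sharp efficiency of
finitely many impulse controls.
\end{abstract}

\section{Introduction and main results}

Let $\Omega\subset\mathbb R^n$, $n\ge1$, be a bounded connected open set, and
let $T>0$. We study the real solutions $u\in C([0,T];L^2(\Omega))$ of
\begin{equation}\label{eq}
\left\{
\begin{array}{ll}
\partial_tu-\Delta u+au+b\cdot\nabla u=0&\text{in }\Omega\times(0,T),\\
u=0&\text{on }\partial\Omega\times(0,T),
\end{array}\right.
\end{equation}
under either of the following assumptions.
\begin{itemize}
\item[(H1)] $\Omega$ is convex, $b\in L^\infty(\Omega\times(0,T))^n$, and $a$
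and $\dv b$ belong to $L^\infty(0,T;L^q(\Omega))$ for some $q>n$ with $q\ge2$.
\item[(H2)] $\partial\Omega$ is of class $C^2$,
$a\in L^\infty(\Omega\times(0,T))$, and $b=0$.
\end{itemize}
We fix a nonempty open set $\omega\subset\Omega$ such that
$\Omega\setminus\overline\omega\ne\emptyset$. The norm of $L^2(\Omega)$ is
written $\|\cdot\|$. Unless stated otherwise, $C$ denotes positive constants
which depend only on $\Omega,\omega,T,a,b$. They never depend on the times of
observation.

For a nonempty set $E\subset[0,T]$, let $K(E)\in(0,\infty]$ be the best
constant in
\begin{equation}\label{obsE}
\|u(T)\|\le K\sup_{t\in E}\|u(t)\|_{L^1(\omega)} .
\end{equation}
For a finite Borel measure $\mu$ on $[0,T]$, let $K(\mu)$ be the best constant
in
\begin{equation}\label{obsmu}
\|u(T)\|\le K\int_{[0,T]}\|u(t)\|_{L^1(\omega)}\,d\mu(t).
\end{equation}
Phung and Wang \cite{PW} asked from which sets of times \eqref{eq} is
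observable. They used the measures $\mu=1_E\,dt$; the forms \eqref{obsE} and
\eqref{obsmu} keep the question meaningful when $|E|=0$. The following cases
were known.

If $E$ is a single point, observability fails, and it is replaced by an
interpolation inequality. For each ball $B\subset\Omega$ there are
$\theta\in(0,1)$ and $C$ such that every solution on
$[s,t]\subset[0,T]$ satisfies
\begin{equation}\label{interp}
\|u(t)\|\le e^{C/(t-s)}\,\|u(t)\|_{L^2(B)}^{\theta}\,\|u(s)\|^{1-\theta}.
\end{equation}
This is \cite[Proposition 2.2]{PW} under (H1), where no condition on $\dv b$
is needed, and \cite[Lemma 5]{PWZ} under (H2).

If $E$ is an interval of length $\delta$, observability goes back to
\cite{FI,LR}. For the heat equation, the logarithm of the constant is of order
$1/\delta$; see \cite{FZ,M1}.

If $E$ has positive measure, then $K(1_E\,dt)<\infty$. This was proved in
\cite{W} for the heat equation and in \cite{PW,PWZ} for \eqref{eq}. Later work
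has mostly concerned the spatial set. Space-time sets of positive measure were
treated in \cite{AEWZ,EMZ} for analytic coefficients, and very recently in
\cite{Z,WZ} for bounded potentials. Spatial sets of measure zero were treated
in \cite{BM,HWW}.

If $E$ has measure zero, Burq and Moyano \cite{BM} proved observability for
autonomous equations along sequences whose gaps decrease at most
geometrically. The cost of approximate control by one impulse was bounded in
\cite{PWX}. To our knowledge, no necessary and sufficient condition on $E$ was
available, even for the heat equation on an interval.

This paper answers the question, for sets and for measures. Define
\begin{equation}\label{cap}
\capa E=\sup\Big\{\prod_{m=1}^\infty(t_m-t_{m+1})^{2^{-m}}\ ;\
t_1>t_2>\cdots,\ t_m\in E\Big\},
\end{equation}
with $\capa E=0$ if $E$ contains no infinite decreasing sequence. The product
is positive exactly when $\sum2^{-m}\log\frac1{t_m-t_{m+1}}<\infty$. This is a
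condition of the kind found by Brjuno \cite{B} for small divisors.

\begin{thm}\label{thmE}
For every nonempty $E\subset[0,T]$,
\begin{equation}\label{mainE}
\frac1C\exp\Big(\frac1{C\capa E}\Big)\le K(E)\le\exp\Big(\frac C{\capa E}\Big).
\end{equation}
In particular, \eqref{obsE} holds if and only if $\capa E>0$.
\end{thm}

The class of observable sets is thus the same for all
$\Omega,\omega,a,b$. The examples below are justified by Proposition
\ref{propcap}.
\begin{itemize}
\item One has $\capa E\ge|E|/4$, with equality for intervals. It follows that
every measurable $E$ of positive measure satisfies
\begin{equation}\label{unif}
\|u(T)\|\le e^{C/|E|}\int_{\omega\times E}|u|\,dx\,dt .
\end{equation}
This is the theorem of \cite{PW}, with a constant which depends on $E$ only
through $|E|$ and is of the optimal form.
\item For $\beta>1$, the set $\{Te^{-\beta^m};\ m\ge1\}$ is observable if and
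only if $\beta<2$. The set $\{T-T/m;\ m\ge1\}$ is not observable, so the
direction of time matters.
\item Every set of positive Hausdorff dimension is observable. Positive
Hausdorff measure for the gauge $(\log\log\frac1r)^{-\gamma}$ is sufficient
when $\gamma>1$, but not when $\gamma=1$.
\end{itemize}

We turn to measures. A \emph{ladder} for $\mu$ consists of times
$T\ge t_1>t_2>\cdots\ge0$ and an unbounded sequence of positive numbers $L_m$
such that, for all $m\ge1$,
\begin{equation}\label{ladder}
L_{m+1}=\delta_mL_m^2\qquad\text{and}\qquad\mu(J_m)\ge e^{-L_m},
\end{equation}
where
\[
\delta_m=t_m-t_{m+1},\qquad J_1=[t_1,T],\qquad
J_{m+1}=[t_{m+1},t_{m+1}+\delta_m/2].
\]
The intervals $J_m$ are disjoint, and we call them the \emph{rungs}. Let
$\LL(\mu)$ be the infimum of $L_1$ over all ladders, with $\LL(\mu)=\infty$ if
there is none. Since $TL_{m+1}\le(TL_m)^2$, we have $\LL(\mu)\ge1/T$.

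\begin{thm}\label{thmmu}
For every Borel measure $\mu$ on $[0,T]$ of mass at most $1$,
\begin{equation}\label{mainmu}
\frac1C\,e^{\LL(\mu)/C}\le K(\mu)\le e^{C\LL(\mu)} .
\end{equation}
In particular, \eqref{obsmu} holds if and only if $\mu$ has a ladder.
\end{thm}

Both theorems remain true with $L^2(\omega)$ in place of $L^1(\omega)$. The
upper bounds use neither the condition on $\dv b$ nor the condition
$\Omega\setminus\overline\omega\neq\emptyset$. We do not determine the optimal
constants in the exponents.

The two halves of the theorems come from the same inequality:
\begin{align*}
\text{\eqref{interp} on a ball inside }\omega
&\ \Longrightarrow\ \text{a ladder gives observability},\\
\text{\eqref{interp} on a ball outside }\omega
&\ \Longrightarrow\ \text{a null control contains a ladder}.
\end{align*}
The first implication sharpens the telescoping arguments of \cite{M2,PW}. The
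second is the main new step. It shows that, whatever the control does, one
burst of control followed by a pause of length $\delta$ can at best turn a
state of size $e^{-L}$ into one of size $e^{-C\delta L^2}$. Its ingredients
are the logarithmic convexity of \cite{BT} and Gaussian off-diagonal bounds.
Such bounds were used in \cite{FZ,M1} to estimate the cost from below on an
interval.

Section 2 contains the proofs of Theorems \ref{thmE} and \ref{thmmu}. Section
3 applies them to null controllability, to the bang-bang property and to
impulse controls. The elementary properties of the capacity are proved in the
Appendix.

\section{Proof of Theorems \ref{thmE} and \ref{thmmu}}

\subsection{Preliminary results}

We need three propositions. The first is proved in the Appendix, and the other
two in Subsections 2.4 and 2.5.

\begin{prop}\label{propcap}
Let $E\subset[0,T]$.
\begin{itemize}
\item[(i)] $\capa\overline E=\capa E$. If $E$ is measurable, then
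$\capa E\ge|E|/4$, with equality for intervals.
\item[(ii)] If $\mu$ is carried by $\overline E$, then
$\LL(\mu)\ge1/(2\capa E)$. If $\capa E>0$, some probability measure $\mu$
carried by $E$ satisfies $\LL(\mu)\le4\max(1,T)/\capa E$.
\item[(iii)] If $E=\{e_m\}$, with $0<e_{m+1}\le e_m/2$ for large $m$, then
$\capa E>0$ if and only if $\sum2^{-m}\log(1/e_m)<\infty$.
\item[(iv)] Let $g$ be a nondecreasing gauge with
$\int_0g(r)\frac{dr}{r\log(1/r)}<\infty$. If $\mathcal H^g(E)>0$, then
$\capa E>0$. For $g(r)=1/\log\log(1/r)$, there is a compact set with
$\mathcal H^g(E)>0$ and $\capa E=0$.
\end{itemize}
\end{prop}

By the Sobolev inequality, $\|aw+b\cdot\nabla w\|\le C\|\nabla w\|$ for
$w\in H^1_0(\Omega)$. Multiplying $u$ by $e^{-C_0t}$ adds $C_0$ to $a$, and
changes $K(E)$ and $K(\mu)$ by bounded factors. So we assume in this section
that
\begin{equation}\label{norm}
\int_\Omega(aw+b\cdot\nabla w)\,w\,dx\ge-\tfrac12\|\nabla w\|^2
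\qquad\text{for all }w\in H_0^1(\Omega)\text{ and a.e. }t .
\end{equation}
After reversal of time, the adjoint of \eqref{eq} is the Dirichlet problem for
\begin{equation}\label{adj}
\partial_ty-\Delta y+\check ay+\check b\cdot\nabla y=0,
\end{equation}
where $\check a(t)=(a-\dv b)(T-t)$ and $\check b(t)=-b(T-t)$. These
coefficients again satisfy (H1) or (H2), as well as \eqref{norm}. Hence
\eqref{interp} holds for \eqref{adj}.

We fix a ball $B_*\subset\Omega$ with $\rho:=\dist(B_*,\omega)>0$, and put
$\kappa=\min(1,\rho^2/8)$.

\begin{prop}\label{propfree}
Let $v$ solve \eqref{eq} or \eqref{adj} on $[s,T]$, with $v(s)\ne0$. Then
$\|v(t)\|$ is positive and nonincreasing. For $s<t\le T$, put
\[
N(t)=\frac{\|\nabla v(t)\|^2}{\|v(t)\|^2},\qquad\delta=t-s,\qquad
\Theta=\log\frac{\|v(s)\|}{\|v(t)\|}.
\]
\begin{itemize}
\item[(i)] If $s<\tau\le t$, then $N(t)\le e^{C(t-\tau)}N(\tau)$ and
$\|v(t)\|\ge e^{-CN(\tau)(t-\tau)}\|v(\tau)\|$.
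\item[(ii)] $N(t)\le C\Theta/\delta$ and
$\|\nabla v(t)\|\le C\delta^{-1/2}\|v(s)\|$.
\item[(iii)] $\displaystyle\log\frac{\|v(t)\|}{\|v(t)\|_{L^1(\omega)}}
\le C_1\Big(\frac1\delta+\sqrt{\frac\Theta\delta}\,\Big)$, where $C_1$ is a
constant of the same kind as $C$.
\item[(iv)] If $v(s)$ vanishes outside $\omega$, then
$\|v(t)\|_{L^2(B_*)}\le Ce^{-\rho^2/(4\delta)}\|v(s)\|$.
\end{itemize}
\end{prop}

Let $U(t,s)$ be the evolution family of \eqref{adj}. It consists of
contractions. Let $\nu$ be a Borel measure on $[0,T]$ of mass at most $1$, and
let $\check\nu$ be its image under $t\mapsto T-t$. A \emph{control} is an
element $h\in L^\infty(\nu;L^2(\omega))$, extended by zero outside $\omega$.
Its norm is written $\|h\|_\infty$. The controlled state is
\begin{equation}\label{mild}
y(t)=U(t,0)y_0+\int_{[0,t]}U(t,s)h(s)\,d\nu(s).
\end{equation}
It is right-continuous, and it solves \eqref{adj} with right-hand side
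$h\,d\nu$. For each solution $u$ of \eqref{eq},
\begin{equation}\label{dual}
\langle y(T),u(0)\rangle=\langle y_0,u(T)\rangle
+\int_{[0,T]}\langle h(s),u(T-s)\rangle\,d\nu(s).
\end{equation}
Given $k\ge1$ and $s\in[0,T]$, we say that $y$ is \emph{$k$-large at $s$} if
\[
\|y(t)\|\ge e^{-k}\qquad\text{for all }t\in[s,s+2\kappa/k]\cap[0,T].
\]

\begin{prop}\label{propstep}
There is a constant $A\ge2/\kappa$, depending only on $\Omega,\omega,T,a,b$,
with the following properties. Let $y$ be given by \eqref{mild} with
$\|y_0\|+\|h\|_\infty\le1$. Let $k\ge1$ and $s\in[0,T]$.
\begin{itemize}
\item[(i)] If $\nu([0,s))\le e^{-k}$ and
$\|U(t,0)y_0\|_{L^2(B_*)}\ge Ae^{-k}$ for all $t\in[0,T]$, then $y$ is
$k$-large at $s$.
\item[(ii)] If $y$ is $k$-large at $s$, then either
\begin{equation}\label{stop}
\|y(T)\|\ge e^{-A(1+T)k^2},
\end{equation}
or there is $\delta\in[\kappa/k,T-s]$ such that, with $k'=A\delta k^2$,
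\begin{equation}\label{go}
\nu([s+\delta/2,s+\delta])\ge e^{-k'}\qquad\text{and}\qquad
y\text{ is $k'$-large at }s+\delta .
\end{equation}
\end{itemize}
\end{prop}

Note that $k'\ge A\kappa k\ge2k$ in \eqref{go}.

\subsection{Proof of Theorem \ref{thmmu}}

Since $\|\cdot\|_{L^1(\omega)}\le|\omega|^{1/2}\|\cdot\|_{L^2(\omega)}$, it is
enough to prove the upper bound for $L^1(\omega)$ and the lower bound for
$L^2(\omega)$.

\medskip
\emph{Step 1. The upper bound.} Take a ladder for $\mu$, a solution with
$u(T)\ne0$, and any $S>\int\|u(t)\|_{L^1(\omega)}d\mu$. The function
$\ell(t)=\log(\|u(t)\|/S)$ is bounded and nonincreasing on $[0,T]$. Fix
$\Gamma>1+2C_1$ so large that $(\Gamma-1-2C_1)^2\ge2C_1^2\Gamma$.

Suppose that $\ell(T)\ge\Gamma L_1$. We show by induction that
\begin{equation}\label{climb}
\ell\ge\Gamma L_m\quad\text{on }J_m .
\end{equation}
For $m=1$ this follows from monotonicity. Assume it for some $m$. If
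$L_{m+1}\le L_m$, monotonicity gives it for $m+1$. Otherwise
$1/\delta_m<L_m$. By \eqref{ladder}, some $t\in J_m$ satisfies
$\|u(t)\|_{L^1(\omega)}\le Se^{L_m}$. Let $s$ be the right endpoint of
$J_{m+1}$, so that $t-s\ge\delta_m/2$. Since $\ell(t)\ge\Gamma L_m>0$,
Proposition \ref{propfree}(iii) gives
\[
(\Gamma-1)L_m\le C_1\Big(2L_m+\sqrt{2\ell(s)/\delta_m}\Big).
\]
Hence $\ell(s)\ge\Gamma\delta_mL_m^2=\Gamma L_{m+1}$, which proves
\eqref{climb} for $m+1$.

Now \eqref{climb} is impossible, because $(L_m)$ is unbounded. Therefore
$\|u(T)\|\le e^{\Gamma L_1}S$, and $K(\mu)\le e^{\Gamma\LL(\mu)}$.

\medskip
\emph{Step 2. A null control contains a ladder.} Fix $\phi\in L^2(\Omega)$,
with $\|\phi\|=1$, which does not vanish identically on $B_*$. The function
$t\mapsto\|U(t,0)\phi\|_{L^2(B_*)}$ is continuous. It is positive by
Proposition \ref{propfree} and \eqref{interp}. Let $c_0\in(0,1]$ be its
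minimum on $[0,T]$. We claim that if a control with $\|h\|_\infty\le K$ drives
$y_0=\phi$ to $y(T)=0$, then
\begin{equation}\label{claim}
K\ge C^{-1}e^{\LL(\check\nu)/C}.
\end{equation}

Divide $y$ and $h$ by $1+K$, and put $k_1=\log(2A(1+K)/c_0)\ge1$. Let $s_1$ be
the smallest $s$ with $\nu([0,s])\ge e^{-k_1}$, and let $s_1=T$ if there is
none. By Proposition \ref{propstep}(i), $y$ is $k_1$-large at $s_1$. Since
$y(T)=0$, we have $s_1<T$, and thus $\nu([0,s_1])\ge e^{-k_1}$.

For the same reason, \eqref{stop} never holds. So Proposition
\ref{propstep}(ii) can be applied indefinitely. It yields
$s_{m+1}=s_m+\delta_m\le T$ and $k_{m+1}=A\delta_mk_m^2\ge2k_m$ such that
\[
\nu([s_m+\delta_m/2,s_{m+1}])\ge e^{-k_{m+1}} .
\]
Then $t_m=T-s_m$ and $L_m=Ak_m$ form a ladder for $\check\nu$. Hence
$\LL(\check\nu)\le Ak_1$. Finally, \eqref{mild} at time $T$ gives
$K\ge\|U(T,0)\phi\|\ge c_0$, so that $1+K\le CK$. This proves \eqref{claim}.

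\medskip
\emph{Step 3. The lower bound.} Suppose that \eqref{obsmu} holds with
$L^2(\omega)$ and a constant $K$. Take $\nu=\check\mu$. The map
\begin{equation}\label{functional}
u(T-\cdot)|_\omega\longmapsto-\langle\phi,u(T)\rangle
\end{equation}
is a linear form of norm at most $K$ on a subspace of
$L^1(\nu;L^2(\omega))$. By the Hahn--Banach theorem it is represented by a
control with $\|h\|_\infty\le K$. By \eqref{dual}, this control drives $\phi$
to zero. Now \eqref{claim} completes the proof. \qed

\subsection{Proof of Theorem \ref{thmE}}

If $\mu$ is a probability measure carried by $E$, then $K(E)\le K(\mu)$. So
the upper bound follows from Theorem \ref{thmmu} and Proposition
\ref{propcap}(ii).

Conversely, suppose that \eqref{obsE} holds with $L^2(\omega)$ and a constant
$K$. Then \eqref{functional} has norm at most $K$ on a subspace of
$C(T-\overline E;L^2(\omega))$. The dual of this space consists of the
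$L^2(\omega)$-valued measures of finite variation. By the Hahn--Banach and
Radon--Nikodym theorems, \eqref{functional} is represented by $h\,d\nu$, where
$\nu$ is a probability measure carried by $T-\overline E$ and
$\|h\|_\infty\le K$. This control drives $\phi$ to zero. The lower bound
follows from \eqref{claim} and Proposition \ref{propcap}(ii). \qed

\medskip
To deduce \eqref{unif}, let $S=\int_{\omega\times E}|u|$. The set $E'$ of
those $t\in E$ for which $\|u(t)\|_{L^1(\omega)}\le2S/|E|$ has measure at
least $|E|/2$. Thus $\capa E'\ge|E|/8$, and we apply \eqref{mainE} to $E'$.

\subsection{Proof of Proposition \ref{propfree}}

\emph{Step 1. Logarithmic convexity.} We recall the computation of \cite{BT}.
Write $\partial_tv-\Delta v=f$, where $\|f\|\le C\|\nabla v\|$, and put
$w=-\Delta v-Nv$. As long as $v\neq0$, we have for almost every time
\[
N'=\frac{2\langle f,w\rangle-2\|w\|^2}{\|v\|^2}
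\le\frac{\|f\|^2}{2\|v\|^2}\le CN .
\]
The energy identity, \eqref{norm} and the Poincar\'e inequality give
\begin{equation}\label{rate}
\tfrac12N\le-\frac d{dt}\log\|v\|\le CN .
\end{equation}
These two inequalities show that $\|v\|$ decreases and never vanishes, and
they prove (i).

For $\tau\in[t-\delta/2,t]$, they also give
\begin{equation}\label{late}
N(\tau)\le\frac C\delta\int_s^{s+\delta/2}N\le\frac{C\Theta}\delta .
\end{equation}
This proves (ii), since
$\|\nabla v(t)\|^2=N(t)e^{-2\Theta}\|v(s)\|^2$ and $\Theta e^{-2\Theta}\le1$.

\medskip
\emph{Step 2. Proof of} (iii). Let $B\subset\omega$ be a ball, and let
$\sigma=\frac12\min(\delta,\sqrt{\delta/\Theta})$. By \eqref{rate} and
\eqref{late},
\[
\log\frac{\|v(t-\sigma)\|}{\|v(t)\|}\le\frac{C\sigma\Theta}\delta .
\]
Applying \eqref{interp} on $[t-\sigma,t]$, we get
\[
\log\frac{\|v(t)\|}{\|v(t)\|_{L^2(B)}}
\le C\Big(\frac1\sigma+\frac{\sigma\Theta}\delta\Big)
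\le C\Big(\frac1\delta+\sqrt{\frac\Theta\delta}\,\Big).
\]
For autonomous equations, an estimate of this form is used in \cite{PWX}. By
the Nash and Poincar\'e inequalities,
\[
\|v(t)\|_{L^2(B)}^{1+2/n}\le C\sqrt{N(t)}\,\|v(t)\|\,\|v(t)\|_{L^1(B)}^{2/n}.
\]
Since $\log(C\sqrt{N(t)})\le C\sqrt{\Theta/\delta}$ by (ii), we obtain (iii).

\medskip
\emph{Step 3. Proof of} (iv). This is the Davies--Gaffney argument \cite{D}.
Let $\xi>0$ and $w=e^{\xi\dist(\cdot,\omega)}v$. The energy identity and
\eqref{norm} give
\[
\tfrac12\frac d{dt}\|w\|^2\le(\xi^2+\xi\|b\|_{L^\infty})\|w\|^2 .
\]
Since $w(s)=v(s)$, it follows that
\[
\|v(t)\|_{L^2(B_*)}\le
\exp\big(-\xi\rho+(\xi^2+\xi\|b\|_{L^\infty})\delta\big)\|v(s)\|.
\]
The choice $\xi=\rho/(2\delta)$ gives (iv). \qed

\subsection{Proof of Proposition \ref{propstep}}

None of the constants $C,R_0,R_*,A_1,A_2$ below depends on $A$. We increase
$A$ finitely many times. A solution of \eqref{adj} is called \emph{free}.

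By Proposition \ref{propfree}(iv) and the choice of $\kappa$, a control acting
for a short time is hardly seen on $B_*$. Precisely, for every $k\ge1$,
\begin{equation}\label{far}
\Big\|\int_{[s,t]}U(t,r)h(r)\,d\nu(r)\Big\|_{L^2(B_*)}\le Ce^{-k}
\qquad\text{if }0\le t-s\le2\kappa/k .
\end{equation}
Under the assumptions of (i), \eqref{mild} and \eqref{far} give
$\|y(t)\|\ge(A-1-C)e^{-k}$ for these $t$. This proves (i) when $A\ge C+2$.

We prove (ii) in four steps. Put $\sigma=\kappa/k$.

\medskip
\emph{Step 1. Choice of $\delta$.} If $s+2\sigma\ge T$, then
$\|y(T)\|\ge e^{-k}$ and \eqref{stop} holds. So assume $s+2\sigma<T$. Let
$\delta$ be the smallest $d\in[\sigma,T-s]$ such that
\[
\nu([s+d/2,s+d])\ge e^{-Adk^2},
\]
and let $\delta=T-s$ if there is no such $d$. The minimum exists in the first
case because the left side is upper semicontinuous in $d$.

It suffices to prove that $y$ is $k'$-large at $s+\delta$, where
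$k'=A\delta k^2$. Indeed, this gives \eqref{go} in the first case and
\eqref{stop} in the second. Since $k'\ge2k$, we have $2\kappa/k'\le\sigma$.

If $\delta=\sigma$, then
$[s+\delta,s+\delta+2\kappa/k']\subset[s,s+2\sigma]$, and there is nothing to
prove. From now on, assume $\delta>\sigma$.

\medskip
\emph{Step 2. Dyadic decomposition of the pause.} Choose the integer $p\ge0$
such that $d_0:=2^{-p}\delta\in(\sigma,2\sigma]$. For $-1\le j\le p$, put
$d_j=2^jd_0$ and $\tau_j=s+d_j$. Thus $\tau_p=s+\delta$. Letting $d$ increase
to $d_j$ and using the minimality of $\delta$, we get
\begin{equation}\label{small}
\nu([\tau_{j-1},\tau_j))\le e^{-Ad_jk^2}\qquad\text{and}\qquad
d_jk^2\ge2^j\kappa k\qquad(0\le j\le p).
\end{equation}

Let $z_j$ be given by \eqref{mild} with $h$ replaced by $1_{[0,\tau_j)}h$.
Then $\|z_j\|\le1$, $z_j=y$ on $[0,\tau_j)$, and $z_j$ is free on
$[\tau_j,T]$. Moreover,
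\begin{equation}\label{diff}
\|z_j(t)-z_{j-1}(t)\|\le e^{-Ad_jk^2}\qquad(0\le t\le T,\ 0\le j\le p).
\end{equation}

For nonzero $w\in H^1_0(\Omega)$, write
\[
\|w\|_k=\|w\|+k^{-1}\|\nabla w\|,\qquad R(w)=\|w\|_k/\|w\|\ge1 .
\]
By Proposition \ref{propfree}(i), there is a constant $C_2$ such that a
nonzero free solution satisfies
\begin{equation}\label{evol}
R(v(t))\le e^{C_2(t-\tau)}R(v(\tau)),\qquad
\|v(t)\|\ge e^{-C_2k^2R(v(\tau))^2(t-\tau)}\|v(\tau)\|
\end{equation}
whenever $t\ge\tau$ and $\tau$ is later than its initial time.

Put $v_j=z_{j-1}(\tau_j)$ for $0\le j\le p$. For
$t\in[\tau_{-1},\tau_0)\subset[s,s+2\sigma]$ we have $z_0(t)=y(t)$. So
\eqref{diff} and $A\kappa\ge2$ give
\[
\|z_{-1}(t)\|\ge e^{-k}-e^{-2k}\ge e^{-2k}.
\]
By continuity, $\|v_0\|\ge e^{-2k}$. Proposition \ref{propfree}(ii), applied
to $z_{-1}$ on $[\tau_{-1},\tau_0]$, yields
\[
\frac{\|\nabla v_0\|^2}{\|v_0\|^2}\le\frac{Ck}{d_0}\le\frac{Ck^2}\kappa .
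\]
Hence $R(v_0)\le R_0$ for some constant $R_0$.

\medskip
\emph{Step 3. The rate of decay does not increase much during the pause.} Put
\[
R_*=R_0e^{C_2T+4},\qquad A_1=C_2R_*^2+2/\kappa .
\]
We claim that, if $A$ is large enough, then for $0\le j\le p$
\begin{equation}\label{ind}
R(v_j)\le R_0\exp\big(C_2(\tau_j-\tau_0)+4(1-2^{-j})\big)\le R_*,\qquad
\|v_j\|\ge e^{-A_1d_jk^2}.
\end{equation}
For $j=0$, this follows from Step 2, because $2k\le2d_0k^2/\kappa$.

Assume \eqref{ind} for some $j<p$. Write $v_{j+1}=w+r$, where
\[
w=z_{j-1}(\tau_{j+1}),\qquad r=(z_j-z_{j-1})(\tau_{j+1}).
\]
Since $\tau_{j+1}-\tau_j=d_j$ and $d_{j+1}=2d_j$, \eqref{evol} and
\eqref{small} give
\[
R(w)\le e^{C_2d_j}R(v_j),\qquad
\|w\|\ge e^{-(A_1+C_2R_*^2)d_jk^2}\ge2e^{-A_1d_{j+1}k^2}.
\]
The function $z_j-z_{j-1}$ is free on $[\tau_j,T]$. By \eqref{diff} and
Proposition \ref{propfree}(ii),
\[
\|r\|_k\le\big(1+C(d_jk^2)^{-1/2}\big)e^{-Ad_jk^2}\le Ce^{-Ad_jk^2}.
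\]
Therefore, if $A$ is large enough, independently of $j$ and $k$,
\[
\frac{\|r\|_k}{\|w\|}\le Ce^{-(A-2A_1)\kappa2^j}\le\varepsilon:=2^{-j-1}.
\]
It follows that $\|v_{j+1}\|\ge\|w\|/2$, and that
\[
R(v_{j+1})\le\frac{R(w)+\varepsilon}{1-\varepsilon}\le e^{4\varepsilon}R(w).
\]
This proves \eqref{ind} for $j+1$.

\medskip
\emph{Step 4. The next burst of control has no time to reach $B_*$.} Let
$t\in[\tau_p,\tau_p+2\kappa/k']$ with $t\le T$, and let $z=z_{p-1}$. Since
$t-\tau_p\le\sigma\le\delta$, \eqref{evol} and \eqref{ind} give
$\|z(t)\|\ge e^{-2A_1\delta k^2}$.

The function $z$ is free on $[\tau_{p-1},t]$. This interval has length at
least $\delta/2$, and $\|z(\tau_{p-1})\|\le1$. We apply \eqref{interp} to $z$
on the ball $B_*$. Since $1/\delta\le\delta k^2/\kappa^2$, there is a constant
$A_2$ such that
\[
\|z(t)\|_{L^2(B_*)}\ge e^{-A_2\delta k^2}.
\]
On the other hand,
\[
y(t)-z(t)=\int_{[\tau_{p-1},\tau_p)}U(t,r)h(r)\,d\nu(r)
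+\int_{[\tau_p,t]}U(t,r)h(r)\,d\nu(r).
\]
The first term has norm at most $e^{-k'}$, by \eqref{small}. The second has
norm at most $Ce^{-k'}$ in $L^2(B_*)$, by \eqref{far} with $k'$ in place of
$k$. Hence
\[
\|y(t)\|\ge e^{-A_2\delta k^2}-(1+C)e^{-A\delta k^2}.
\]
Since $\delta k^2\ge\kappa$, the right side is at least $e^{-k'}$ as soon as
$e^{(A-A_2)\kappa}\ge2+C$. So $y$ is $k'$-large at $s+\delta$. \qed

\section{Applications to null controls and bang-bang controls}

In this section we consider the controlled system \eqref{mild}, where $\nu$ is
a Borel measure on $[0,T]$ of mass at most $1$. The class of coefficients is
stable under $(a,b)\mapsto(\check a,\check b)$, so \eqref{adj} is an arbitrary
equation satisfying (H1) or (H2). The statements do not require \eqref{norm}.
When we use Section 2, we first multiply $y$ and $h$ by $e^{-C_0t}$.

Let $\nu_s$ be the restriction of $\nu$ to $(s,T]$, and put
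\[
\mathcal S=\{s\in[0,T);\ \LL(\check\nu_s)<\infty\}.
\]
If $s\in\mathcal S$, then $[0,s]\subset\mathcal S$. Removing the first rung of
a ladder shows that $\mathcal S$ has no largest element. Thus
$\mathcal S=[0,\tau^*)$ for some $\tau^*\in[0,T]$. In the same way,
$\tau^*>0$ if and only if $\LL(\check\nu)<\infty$.

\subsection{All states or none}

\begin{thm}\label{thm01}
If $s<\tau^*$, every state at time $s$ can be driven to zero at time $T$ by a
control acting on $(s,T]$, whose norm is at most a constant times that of the
state. If $y(T)=0$, then $y=0$ on $[\tau^*,T]$.

In particular, let $F\subset(0,T]$ be compact, and allow as controls all
$L^2(\omega)$-valued measures of finite variation carried by $F$. If
$\capa(T-F)>0$, every initial state can be driven to zero. If
$\capa(T-F)=0$, no nonzero initial state can.
\end{thm}

\begin{proof}
Let $s<\tau^*$. A ladder for $\check\nu_s$ has its times in $[0,T-s]$. So the
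first statement follows from Theorem \ref{thmmu} on that interval and the
duality argument of Subsection 2.2.

Next, suppose that $y(T)=0$ and $y(s)\ne0$. After multiplication by a
constant, we may assume $\|y_0\|+\|h\|_\infty\le1$. By right-continuity, $y$
is $k$-large at $s$ when $k$ is large enough. We iterate Proposition
\ref{propstep}(ii) from $(s,k)$, as in Subsection 2.2. All the intervals in
\eqref{go} lie in $(s,T]$, and they give a ladder for $\check\nu_s$. Hence
$s<\tau^*$.

The assertions on $F$ follow from Proposition \ref{propcap}(ii). For the last
one, write a given control as $h\,d\nu$, where $\nu$ is a probability measure
on $F$ and $h$ is bounded. Then $\tau^*=0$ and $y(0)=y_0$.
\end{proof}

\subsection{Norm optimal bang-bang control}

\begin{thm}\label{thmbb}
Assume $\tau^*>0$ and $y_0\ne0$. Among the controls which drive $y_0$ to zero
at time $T$, exactly one, $h^*$, has the least norm $M$. One has $M>0$ and
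\begin{equation}\label{bb}
\|h^*(s)\|_{L^2(\omega)}=
\begin{cases}
M&\text{for $\nu$-a.e. }s<\tau^*,\\
0&\text{for $\nu$-a.e. }s>\tau^*.
\end{cases}
\end{equation}
\end{thm}

\begin{rem}
For $\nu$ proportional to $1_{(\tau,T)}\,dt$, this is
\cite[Theorem 3.1]{PW}. The proof given there uses null controllability from
every set of positive measure. That property fails for general $\nu$, for
instance at an atom, and we replace it by approximate controllability. Theorem
\ref{thmbb} covers impulse controls and controls carried by Cantor sets. The
second line of \eqref{bb} comes from the necessity of the ladder condition.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thmbb}]
\emph{Step 1. Existence.} The set of null controls is nonempty by Theorem
\ref{thm01}. It is weak-$*$ closed by \eqref{dual}. So it contains an element
$h^*$ of least norm $M$. We have $M>0$ because $U(T,0)$ is injective.

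By Theorem \ref{thm01}, the state vanishes on $[\tau^*,T]$. The equation then
shows that $h^*d\nu=0$ on $(\tau^*,T]$.

\medskip
\emph{Step 2. Bang-bang property.} Suppose that the first line of \eqref{bb}
fails. Then there are $\varepsilon>0$, times $s_1<s_2<\tau^*$ and a Borel set
$F\subset[0,s_1]$ such that $\nu(F)>0$ and $\|h^*\|\le M-\varepsilon$ on $F$.

The states $\int_FU(s_2,s)v(s)\,d\nu(s)$, where $v$ is a control, are dense in
$L^2(\Omega)$. Indeed, if $\psi$ is orthogonal to all of them, then
$U(s_2,s)^*\psi$ vanishes on $\omega$ for some $s\in F$. By \eqref{interp} and
Proposition \ref{propfree}, $\psi=0$.

So a control $v$ supported in $F$ makes the state issued from $y_0$ as small
as we wish at time $s_2$. By Theorem \ref{thm01}, we can choose $v$ so that a
control $w$ supported in $(s_2,T]$, with $\|w\|_\infty\le M/2$, then drives
this state to zero.

For $0<\eta<1$, the control $(1-\eta)h^*+\eta(v+w)$ drives $y_0$ to zero. Its
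norm is at most $M-\varepsilon+\eta\|v\|_\infty$ on $F$, and at most
$M-\eta M/2$ outside $F$. For small $\eta$, this contradicts the minimality of
$M$.

\medskip
\emph{Step 3. Uniqueness.} The mean of two optimal controls is optimal. By
\eqref{bb} and the strict convexity of the norm of $L^2(\omega)$, they
coincide $\nu$-a.e. outside $\{\tau^*\}$. If $\tau^*$ is an atom of $\nu$, the
value there is determined by $y(\tau^*)=0$.
\end{proof}

\subsection{Finitely many impulses}

Fix $0\le r_1<\dots<r_l<T$, and let $\nu$ be the uniform probability measure
on these $l$ instants. The best precision that controls of norm $K$ can
guarantee is
\[
\varepsilon(K)=\sup_{\|y_0\|\le1}\ \inf_{\|h\|_\infty\le K}\|y(T)\| .
\]

\begin{thm}\label{thmfin}
There are $c,C,K_0>0$, depending also on the instants, such that
\[
\exp\big(-C(\log K)^{2^l}\big)\le\varepsilon(K)
\le\exp\big(-c(\log K)^{2^l}\big)\qquad\text{for }K\ge K_0 .
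\]
\end{thm}

Thus each additional impulse squares the exponent. For $l=1$ and autonomous
equations, the upper bound is \cite[Theorem 3.1]{PWX}.

\begin{proof}
We may assume \eqref{norm}. Put $t_m=T-r_m$, $t_{l+1}=0$ and
$S=\int\|u(t)\|_{L^2(\omega)}d\check\nu$. By \eqref{dual} and the Hahn--Banach
theorem, the upper bound follows from
\begin{equation}\label{approx}
\|u(T)\|\le KS+\exp\big(-c(\log K)^{2^l}\big)\|u(0)\| .
\end{equation}
To prove \eqref{approx}, assume $\|u(T)\|>KS$. Then $S>0$ by \eqref{interp},
and $\ell_m:=\log(\|u(t_m)\|/S)\ge\log K$. Proposition \ref{propfree}(iii)
gives $\ell_m\le C(1+\sqrt{\ell_{m+1}})$ for $m\le l$. For large $K$, it
follows that
\[
\log\frac{\|u(0)\|}{\|u(T)\|}\ge\ell_{l+1}-\ell_1\ge c\,\ell_1^{2^l}
\ge c(\log K)^{2^l}.
\]

For the lower bound, take $y_0=\phi$ and any control with $\|h\|_\infty\le K$.
Run the construction of Step 2 in Subsection 2.2, without assuming $y(T)=0$.
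If $s_1=T$, then $\|y(T)\|\ge e^{-k_1}$. Otherwise, the rungs are disjoint and
each contains an atom of $\nu$. So \eqref{stop} holds with $k=k_m$ for some
$m\le l$. Since $k_1\le C\log K$ and $k_{j+1}\le ATk_j^2$, we have
$k_m^2\le C(\log K)^{2^l}$. This completes the proof.
\end{proof}

\section*{Appendix}

\subsection*{Proof of Proposition \ref{propcap}}

Throughout, $\delta_m=t_m-t_{m+1}$.

\medskip
\emph{Proof of} (i). Let $(t_m)$ be a decreasing sequence in $\overline E$,
and let $0<\eta<1/2$. Move each $t_m$ to a point of $E$, by less than $\eta$
times each of the adjacent gaps. The product in \eqref{cap} is multiplied by
at least $1-2\eta$. Hence $\capa\overline E=\capa E$.

Next we prove a covering property. Let $(r_m)$ be a bounded sequence of
positive numbers.
\begin{equation}\label{cover}
\begin{array}{c}
\text{If }\prod r_m^{2^{-m}}>\capa E,\text{ then $E$ is covered}\\
\text{by finitely many intervals of lengths }r_1,r_2,\dots
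\end{array}\tag{A.1}
\end{equation}
Put $t_1=\max\overline E$ and
$t_{m+1}=\max(\overline E\cap(-\infty,t_m-r_m])$, as long as this set is
nonempty. The process stops, since otherwise
$\capa\overline E\ge\prod r_m^{2^{-m}}$. The intervals $(t_m-r_m,t_m]$ then
cover $E$.

Take $r_m=2^{-m}\eta$ with $\eta>4\capa E$. Since $\sum m2^{-m}=2$, the
product equals $\eta/4$, and \eqref{cover} gives $|E|\le\eta$. Thus
$\capa E\ge|E|/4$. If $E$ is an interval, the inequality between the
arithmetic and geometric means gives
\[
4\prod\delta_m^{2^{-m}}=\prod(2^m\delta_m)^{2^{-m}}\le\sum\delta_m\le|E|.
\]

\medskip
\emph{Proof of} (ii). Consider a ladder for a measure carried by
$\overline E$. By \eqref{ladder},
\[
L_{m+1}^{2^{-m}}=L_1\prod_{j\le m}\delta_j^{2^{-j}} .
\]
Since $(L_m)$ is unbounded, $L_1\prod_j\delta_j^{2^{-j}}\ge1$. Each $J_m$
contains a point $t_m'\in\overline E$, and $t_m'-t_{m+1}'\ge\delta_m/2$. Hence
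$\capa E\ge1/(2L_1)$.

Conversely, let $\capa E>0$. Choose a decreasing sequence in $E$ whose product
is at least $\frac12\capa E$, and let $\mu$ give the mass $2^{-m}$ to $t_m$.
Put
\[
P_m=\prod_{j\ge m}\delta_j^{2^{m-1-j}},\qquad\lambda=2\max(1,T),\qquad
L_m=\lambda^{2^{m-1}}/P_m .
\]
Then $0<P_m\le T$ and $P_m^2=\delta_mP_{m+1}$. So $L_{m+1}=\delta_mL_m^2$ and
$L_m\ge2^{2^{m-1}}\ge m$. In particular, $\mu(J_m)\ge2^{-m}\ge e^{-L_m}$. This
is a ladder, and $L_1\le2\lambda/\capa E$.

\medskip
\emph{Proof of} (iii). Removing finitely many points affects neither the
positivity of the capacity nor the convergence of the series. So assume
$e_{m+1}\le e_m/2$ for all $m$. Every decreasing sequence in $E$ satisfies
$\delta_m\le t_m\le e_m$. The sequence $t_m=e_m$ satisfies
$\delta_m\ge e_m/2$. Thus $\capa E$ lies between
$\frac12\prod e_m^{2^{-m}}$ and $\prod e_m^{2^{-m}}$.

\medskip
\emph{Proof of} (iv). Let $\varrho_m=\exp(-(3/2)^m)$. The measure
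$dr/(r\log(1/r))$ gives the mass $\log(3/2)$ to each interval
$(\varrho_m,\varrho_{m-1})$. Hence $\sum g(\varrho_m)<\infty$. For each $j$,
the sequence $r_m=\varrho_{m+j}$ satisfies $\prod r_m^{2^{-m}}>0$. If
$\capa E=0$, we apply \eqref{cover} and let $j\to\infty$. This gives
$\mathcal H^g(E)=0$.

For the example, let $\varrho_j=\exp(-4^{2^j})$, $j\ge0$. Start from
$[0,\varrho_0]$. In each interval of length $\varrho_j$, keep the two extreme
subintervals of length $\varrho_{j+1}$. Let $E$ be the resulting Cantor set.
It can be rescaled to lie in $[0,T]$.

The set $E$ is covered by $2^j$ intervals of length $\varrho_j$. So a
decreasing sequence in $E$ has $\delta_m\le\varrho_j$ for some $m\le2^j$. As
all gaps are less than $1$,
\[
\capa E\le\varrho_j^{\,2^{-2^j}}=\exp(-2^{2^j})\longrightarrow0 .
\]
On the other hand, an interval of length $r\in(\varrho_{j+1},\varrho_j]$ meets
at most two intervals of generation $j$. The natural probability measure of
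$E$ therefore gives it a mass at most
$2^{1-j}\le4\log4/\log\log(1/r)$. By the mass distribution principle,
$\mathcal H^g(E)>0$ for $g(r)=1/\log\log(1/r)$. \qed

\end{document}
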